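\documentclass[12pt]{amsart}

\usepackage{amsfonts,amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Co}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Ad}{\mathbb{A}'}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\e}{\varepsilon}
\newcommand{\ve}{\mathbf{e}}

\begin{document}

\title[Chromatic numbers over number fields]{A Hasse principle for the chromatic number of space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study colourings of $K^d$, for a real number field $K$, in which one distance is forbidden. We first prove a rigidity theorem for rotation-invariant measures on the characters of $K^2$. A compactness argument then shows that the number of colours needed is determined by the completions of $K$ in which the sum of $d$ squares is anisotropic. We deduce that $\chi(\Q(\sqrt2)^3)=\chi(\R^3)$, proving a conjecture of Davies, and that $\chi(\Q(\sqrt n)^2)=\chi(\R^2)$ for all $n$ in an arithmetic progression. We also answer a question of Benda and Perles: no distance gives $\Q^3$ chromatic number three. The value of $\chi(\R^2)$ itself is not determined.
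\end{abstract}

\maketitle

\section{introduction}

Our subject is the arithmetic form of the Hadwiger--Nelson problem. Let $d\ge2$ and $Q(z)=z_1^2+\dots+z_d^2$. For a field $K$ and a non-zero value $r$ of $Q$ on $K^d$, let $G(K^d,r)$ be the graph on $K^d$ in which $z$ and $z'$ are joined when $Q(z-z')=r$. Its chromatic number is denoted by $\chi(K^d,r)$, or by $\chi(K^d)$ if $r=1$. By the de Bruijn--Erd\H os theorem, a graph is $k$-colourable as soon as its finite subgraphs are. Hence $\chi(\R^d)$ is attained on a finite graph, and therefore over some number field. The problem is to understand $\chi(K^d)$ for a given real number field $K$, and to see how small a field can need as many colours as $\R$.

\medskip

The first results suggested that small fields need few colours. Woodall \cite{woodall} proved $\chi(\Q^2)=2$. Benda and Perles \cite{bp} proved $\chi(\Q^3)=2$ and $\chi(\Q^4)=4$, and asked whether $\chi(\Q^3,r)=3$ for some $r$; see \cite{noble} for partial results. Quadratic fields were studied by Johnson \cite{johnson}, Fischer \cite{fischer}, Moorhouse \cite{moorhouse} and Madore \cite{madore}. In particular, $\chi(\Q(\sqrt n)^2)\le4$ for square-free $n\not\equiv47,143,167\pmod{168}$. In contrast, de Grey \cite{degrey} showed that $\chi(\R^2)\ge5$, and a recent preprint of OpenAI \cite{openai} raises this to $6$.

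The closest earlier result is due to Davies \cite{davies}. He proved that $\chi(\Q^d)=\chi(\R^d)$ for $d\ge5$, and that $\chi(\Q(\sqrt n)^4)=\chi(\R^4)$ for some $n$. He conjectured that the latter statement also holds in dimension three, and suspected that the plane might require a more complicated field. He also asked whether any of the planes $\Q(\sqrt n)^2$ contains a five-chromatic unit distance graph, and whether they are all six-colourable.

\medskip

The upper bounds above come from embedding $K$ into one of its completions $K_v$. All useful completions can be collected in a single graph.

\begin{definition}\label{def:local}
Let $S$ be the set of places $v$ of $K$ at which $Q$ is anisotropic, that is, has no non-trivial zero in $K_v^d$. The \emph{local graph} $G_S$ has vertex set $\prod_{v\in S}K_v^d$. Two vertices $(z_v)$, $(z_v')$ are joined if $Q(z_v-z_v')=r$ for every $v\in S$.
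\end{definition}

The set $S$ contains the real places, and no complex place or place above $5$. For $d=2$ it consists of the places where $-1$ is not a square. For $d=3,4$ its finite places are those above $2$ of odd local degree. For $d\ge5$ it has no finite places.

\medskip

The diagonal embedding gives $\chi(K^d,r)\le\chi(G_S)$. Our main result, Theorem \ref{thm:main}, is that nothing is lost:
\[
\chi(K^d,r)=\chi(G_S)\qquad\text{for every real number field $K$ and every $d\ge2$.}
\]
For $K=\Q$ and $d\ge5$ this is Davies's equality. It also has the following consequences, which to our knowledge are new.
\begin{itemize}
\item For $d=3,4$ and square-free $n>1$, we have $\chi(\Q(\sqrt n)^d)=\chi(\R^d)$ if and only if $n\not\equiv1\pmod8$.
\item There is an $N$ such that $\chi(\Q(\sqrt n)^2)=\chi(\R^2)$ for all positive $n\equiv-1\pmod N$. These planes need five colours by \cite{degrey}, and six by \cite{openai}. All real quadratic planes are six-colourable if and only if $\R^2$ is.
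\item $\chi(\Q^3,r)$ is always $2$ or $4$.
\end{itemize}

The method goes back to the work of Malikiosis, Matolcsi and Ruzsa \cite{mmr} on the pyjama problem. They used compactness to turn a question on finitely many rotations into one on all characters of the discrete plane. They then showed, through differences of unit vectors, that a discontinuous character has to spread out on the circle. They also found that rotations from one imaginary quadratic field meet congruence obstructions, which rotations from outside that field can overcome. We follow the same plan with measures on characters, and the congruence obstructions become the finite places of $S$.

Averaging a colouring and projecting it onto the continuous characters is the strategy of \cite{openai}, where a rigidity theorem is proved for the plane over \emph{all} algebraic numbers. Koshelev, Kupavskii and Voronov \cite{kkv} applied that theorem to $\R^3$. We need rigidity over a fixed number field, and we prove it directly. None of our proofs depends on \cite{davies,kkv,openai}.

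\medskip

Section \ref{sec:rigid} contains the rigidity theorem and Section \ref{sec:compact} the compactness argument. The three consequences are derived in Section \ref{sec:small}.

\section{Wild characters are invisible to invariant measures}\label{sec:rigid}

A \emph{character} of an abelian group $W$ is a homomorphism $x:W\to\R/\ZZ$. The dual group is $\widehat W$, and $L^\perp$ is the group of characters vanishing on a subgroup $L$. Vector spaces over $\Q$ are taken with the discrete topology, so their duals are compact. We write $e(t)=e^{2\pi it}$ and $\widehat\mu(z)=\int e(x(z))\,d\mu(x)$.

Let $\Ad$ be the restricted product of $\R$ and the fields $\Q_p$ with $p\ne5$. A finite-dimensional rational vector space $W$ is dense in $W\otimes\Ad$.

\begin{definition}
A character of $W$ is \emph{tame} if it extends continuously to $W\otimes\Ad$, and \emph{wild} otherwise.
\end{definition}

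The tame characters form a $\sigma$-compact subgroup of $\widehat W$. Composition with a linear map preserves tameness, and a character of a direct sum is tame if it is tame on each summand.

For a real number field $K$ we identify $K^2$ with $K(i)$. The rotation group $T_K=\{u\in K(i):u\bar u=1\}$ acts on characters by $(ux)(z)=x(uz)$. Put
\[
F=\Q(i),\qquad \Oo=\ZZ[i],\qquad \alpha=2+i,\qquad \theta=\alpha/\bar\alpha,
\]
and let $L$ be the ring of elements of $F$ with denominator prime to $\alpha$. For $\xi\in\Co$ let $\gamma_\xi(z)=\mathrm{Re}(\xi z)$ mod $1$. A character of $F$ which agrees with some $\gamma_\xi$ on $q\,\Oo[1/5]$, for an integer $q\ge1$, is tame, because this subgroup is open in the topology induced by $F\otimes\Ad$.

\medskip

In the next three lemmas $\nu$ is a $T_\Q$-invariant ergodic probability measure on $\widehat F$ with $\widehat\nu(1)\ne0$. The rotation $\theta$ and the topological analogue of our theorem come from Manners's solution of the pyjama problem \cite{manners}; see \cite{kl} for a quantitative version. The proof adapts the arguments of Rudolph \cite{rudolph} and Host \cite{host}, together with the disjointness argument of Bourgain and Lindenstrauss \cite{bl}. They were combined in a similar way for the full multiplicative group of a field in \cite{lind,el}.

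\begin{lemma}\label{lem:inj}
The map $x\mapsto x|_L$ is injective on a Borel set of full $\nu$-measure.
\end{lemma}

\begin{proof}
For $m\in\ZZ$ let $L_m=\alpha^{-m}L=\theta^{-m}L$. Let $\nu_x^m$ be the conditional measure of $\nu$ on the coset $x+L_m^\perp$, and put $b_m(x)=\nu_x^m(\{x\})$.

Every class of $F/L$ meets $T_\Q$. Indeed, the zero class contains $1$, and any other class contains some $\theta^{-m}c$ with $m\ge1$ and $c$ a unit of $L$. Choose $w\in\Oo$ with $w\equiv c$ mod $\alpha^m$ and $w\equiv1$ mod $\bar\alpha^m$. Then $\theta^{-m}w/\bar w$ lies in this class.

Let $\lambda$ be the distribution of $x-x'$, where $x$ is drawn from $\nu$ and then $x'$ from $\nu_x^0$. It is carried by $L^\perp$, so $\widehat\lambda$ is $L$-periodic. Moreover
\[
\widehat\lambda(z)=\int|\widehat{\nu_x^0}(z)|^2\,d\nu(x)\ge|\widehat\nu(z)|^2 .
\]
As $\widehat\nu$ is constant on $T_\Q$, we get $\widehat\lambda\ge|\widehat\nu(1)|^2$ everywhere. The mean of $\widehat\lambda$ over $L_m/L$ is $\lambda(L_m^\perp)$. Letting $m\to\infty$ gives $\int b_0\,d\nu=\lambda(\{0\})>0$.

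If $u\in T_\Q$ and $uL=L_j$, then $b_m(ux)=b_{m+j}(x)$ almost everywhere. Thus all the $b_m$ have the same distribution. Since $L_{m+1}^\perp$ has finite index in $L_m^\perp$, we also have
\[
b_m(x)=b_{m+1}(x)\,\nu_x^m(x+L_{m+1}^\perp)\le b_{m+1}(x).
\]
Hence the $b_m$ coincide almost everywhere and are invariant. By ergodicity they equal a positive constant. The last display now gives $\nu_x^m(x+L_{m+1}^\perp)=1$ for all $m$, so $\nu_x^0$ is the point mass at $x$. Since $\nu_x^0$ depends only on $x|_L$, the lemma follows.
\end{proof}

For $x\in\widehat F$ there is a unique $\xi(x)$ in the square $[0,1)+i[0,1)$ such that $x^\circ:=x-\gamma_{\xi(x)}$ vanishes on $\Oo$. A priori $x^\circ$ has $25^m$ possible restrictions to $5^{-m}\Oo$. We show that far fewer are needed.

\begin{lemma}\label{lem:count}
There is a Borel set $Y$ with $\nu(Y)>1/2$ such that the characters $x^\circ$, $x\in Y$, have $O(5^{m/10})$ different restrictions to $5^{-m}\Oo$.
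\end{lemma}

\begin{proof}
Fix $\e>0$ so small that $5^{\e m}\sum_{j\le\e m}\binom mj\le5^{m/20}$ for all $m\ge1$. Take a compact set $C$ with $\nu(C)>1-\e/4$ on which $x\mapsto x|_L$ is injective. We claim that there are $\delta>0$ and a fractional ideal $\Gamma$, with $\Oo\subset\Gamma\subset L$, such that for $x,x'\in C$ and $|\xi|\le\delta$
\begin{equation}\label{eq:predict}
x-x'=\gamma_\xi\ \text{ on }\Gamma\quad\Longrightarrow\quad x-x'=\gamma_\xi\ \text{ on }\alpha^{-1}\Gamma .
\end{equation}
Otherwise there are ideals $\Gamma_n$ increasing to $L$ and counterexamples $x_n,x_n',\xi_n$ with $\xi_n\to0$. The group $\alpha^{-1}\Gamma_n/\Gamma_n$ has order $5$ and is generated by $\alpha^{-1}$. So $x_n-x_n'-\gamma_{\xi_n}$ takes a value of order $5$ at $\alpha^{-1}$. A limit point of $(x_n,x_n')$ then consists of two distinct elements of $C$ which agree on $L$, a contradiction.

Let $J_m(x)=\{0\le j<m:\theta^{-j}x\notin C\}$. By the maximal ergodic theorem, the set $Y_1$ of those $x$ with $|J_m(x)|\le\e m$ for all $m$ has measure greater than $3/4$. Cut the unit square into finitely many cells of diameter at most $\delta$, and fix $m$. The \emph{type} of $x\in Y_1$ consists of the cell of $\xi(x)$, the restriction $x^\circ|_\Gamma$, and the set $J_m(x)$. The number of choices for the first two items does not depend on $m$.

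Let $x,x'$ have the same type, let $j<m$ be outside $J_m(x)$, and suppose that $x^\circ=x'^\circ$ on $\alpha^{-j}\Gamma$. This ideal contains $\theta^{-j}\Gamma$, so we may apply \eqref{eq:predict} to $\theta^{-j}x$, $\theta^{-j}x'$ and $\theta^{-j}(\xi(x)-\xi(x'))$. It follows that $x^\circ=x'^\circ$ on
\[
\alpha^{-j}\Gamma+\alpha^{-1}\theta^{-j}\Gamma=\alpha^{-j-1}\Gamma .
\]
When $j\in J_m(x)$, a character of $\alpha^{-j}\Gamma$ has five extensions to $\alpha^{-j-1}\Gamma$. So each type gives at most $5^{\e m}$ restrictions to $\alpha^{-m}\Gamma$, and $Y_1$ gives $O(5^{m/20})$ restrictions to $\alpha^{-m}\Oo$.

The same argument, including Lemma \ref{lem:inj}, works with $\bar\alpha$ in place of $\alpha$ and gives a set $Y_2$. Since $5^{-m}\Oo=\alpha^{-m}\Oo+\bar\alpha^{-m}\Oo$, we can take $Y=Y_1\cap Y_2$.
\end{proof}

Differences of unit vectors now force continuity.

\begin{lemma}\label{lem:tame}
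Almost every $x\in Y$ is tame.
\end{lemma}

\begin{proof}
Let $M=M_m=\lceil5^{3m/20}\rceil$. Call $x$ \emph{$m$-good} if $x=\gamma_\xi$ on $q5^{-m}\Oo$ for some integer $1\le q\le2M$ and some $|\xi|\le2M^2$. Let $B$ be the set of $x\in Y$ which are not $m$-good and for which $x^\circ$ has a given restriction to $5^{-m}\Oo$. Put $u_a=(a+i)/(a-i)$. We claim that the sets $u_aB$, $1\le a\le M$, are disjoint.

Suppose that $u_ax=u_bx'$ with $x,x'\in B$ and $a\ne b$. Then $x'=(w/\bar w)x$, where $w=(a+i)(b-i)$. On $5^{-m}\Oo$ we have $x'-x=\gamma_\eta$ with $|\eta|<2$. Evaluating at $\bar wz$ gives
\[
x\big((w-\bar w)z\big)=\gamma_\eta(\bar wz)\qquad(z\in5^{-m}\Oo).
\]
As $w-\bar w=2i(b-a)$ and $|w|\le2M^2$, the character $x$ is $m$-good, a contradiction.

Hence $\nu(B)\le1/M$. By Lemma \ref{lem:count}, the points of $Y$ which are not $m$-good have measure $O(5^{-m/20})$. By the Borel--Cantelli lemma almost every $x\in Y$ is $m$-good for all large $m$, with parameters $q_m,\xi_m$, say.

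The characters $\gamma_{\xi_m}$ and $\gamma_{\xi_{m+1}}$ agree on $q_mq_{m+1}5^{-m}\Oo$, so $\xi_m-\xi_{m+1}$ lies in $5^m(q_mq_{m+1})^{-1}\Oo$. Its modulus is at most $4M_{m+1}^2$, while $16M_{m+1}^4<5^m$ for large $m$. Therefore $\xi_m$ equals a fixed $\xi$ from some $m_0$ on. Then $x-\gamma_\xi$ vanishes on the sum of the ideals $q_m5^{-m}\Oo$, $m\ge m_0$. As $q_m5^{-m}\to\infty$ in $\Q_5$, this sum contains $q_{m_0}\Oo[1/5]$. So $x$ is tame.
\end{proof}

To pass from $\Q$ to $K$ we bring in the irrational rotations. Here and later we use \emph{weak approximation}: if a smooth quadric over $K$ has a $K$-point, then its $K$-points are dense in the product of its $K_v$-points over any finite set of places.

\begin{theorem}\label{thm:rigid}
Let $K$ be a real number field, and let $\mu$ be a finite $T_K$-invariant measure carried by the wild characters of $K(i)$. Then $\widehat\mu(w)=0$ for all $w\ne0$.
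\end{theorem}

\begin{proof}
Let $K=\Q$ first. If $\widehat\mu(w)\ne0$, then some ergodic component of $\mu$ is carried by wild characters and has non-zero transform at $w$. Its image under $x\mapsto wx$ contradicts Lemma \ref{lem:tame}.

In general, put $E=K(i)$. For $x\in\widehat E$ let $W_x$ be the set of $w\in E$ such that the character $z\mapsto x(wz)$ of $F$ is tame. This is an $F$-subspace of $E$. It is proper when $x$ is wild, and $W_{ux}=u^{-1}W_x$ for $u\in T_K$.

There are countably many subspaces. If $W_x=W$ on a set of positive measure, then $W$ has a finite orbit, so it is fixed by a subgroup $T'$ of finite index in $T_K$. By weak approximation $T_K$ is dense in the group of elements of norm one in $E\otimes\R$. That group is connected, being a product of circles and copies of $\Co^*$, so $T'$ is dense in it too. It also spans $E\otimes\R$ over $\R$, and hence $T'$ spans $E$ over $\Q$. Thus $W$ is a proper ideal of $E$, that is, $W=0$.

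So $W_x=0$ almost everywhere. For $w\ne0$, the image of $\mu$ under $x\mapsto x(w\,\cdot)|_F$ is therefore a $T_\Q$-invariant measure on wild characters. Its transform at $1$ is $\widehat\mu(w)$, which vanishes by the first case.
\end{proof}

\section{From a colouring to the local graph}\label{sec:compact}

Fix a real number field $K$ and a number of colours $k$. Let $V=K^d$ and $\Sigma=\{u\in V:Q(u)=r\}$, and let $\Sigma_v$ be the corresponding sphere in $K_v^d$. We replace colourings by measures on $\widehat V$.

\begin{definition}
A measure $\mu$ on $\widehat V$ belongs to $\M$ if there are a probability space with a measure-preserving action $\tau$ of $V$, and measurable functions $f_1,\dots,f_k\ge0$ with sum $1$, such that
\[
\widehat\mu(z)=\sum_{c=1}^k\int f_c\cdot\tau_zf_c\qquad(z\in V).
\]
\end{definition}

By Bochner's theorem any such data define a measure $\mu$, of mass at most $1$. The probability space can always be taken to be $\Delta^V$ with the shift action, where $\Delta$ is the simplex of probability vectors of length $k$. So $\M$ is convex, weak-$*$ compact, and invariant under linear automorphisms of $V$.

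A proper $k$-colouring of $G(K^d,r)$ is a point of $\Delta^V$. Averaging its translates along a F{\o}lner sequence and passing to a limit, we obtain $\mu\in\M$ with $\widehat\mu=0$ on $\Sigma$.

\medskip

In the next two lemmas $A$ is a second countable locally compact abelian group.

\begin{lemma}\label{lem:restrict}
Let $W$ be a subgroup of $V$, and let $\iota:W\to A$ be a homomorphism with dense image. Let $X$ be the set of $x\in\widehat V$ with $x|_W\in\widehat A\circ\iota$. If $\mu\in\M$, then the restriction of $\mu$ to $X$ belongs to $\M$.
\end{lemma}

\begin{proof}
Let $\mathcal H$ consist of those $f\in L^2$ for which $\|\tau_{z_n}f-f\|_2\to0$ whenever $z_n\in W$ and $\iota z_n\to0$. If the spectral measure of $f$ is carried by $X$, then $f\in\mathcal H$ by dominated convergence. Conversely, if $f\in\mathcal H$, then the function $\langle\tau_zf,f\rangle$ on $W$ comes from a continuous positive definite function on $A$. By Bochner's theorem the spectral measure of $f$ is then carried by $X$. Thus $\mathcal H$ is the spectral subspace belonging to $X$.

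The closed subspace $\mathcal H$ contains the constants and is stable under conjugation and absolute value. Hence the orthogonal projection $P$ onto it is a conditional expectation. The functions $Pf_c$ are non-negative, have sum $1$, and define the restriction of $\mu$ to $X$.
\end{proof}

\begin{lemma}\label{lem:extract}
Let $\iota:V\to A$ be a homomorphism with dense image, and let $\mu\in\M$ be carried by $\widehat A\circ\iota$, so that $\widehat\mu$ can be viewed as a continuous function on $A$. Let $H$ be a finite graph and $h$ a map from its vertices to $A$. If
\[
\sum_{ab\in E(H)}\widehat\mu\big(h(a)-h(b)\big)<1,
\]
then $H$ is $k$-colourable.
\end{lemma}

\begin{proof}
By continuity we may assume that $h(a)=\iota z_a$ with $z_a\in V$. Pick a random point $\omega$ of the probability space. Then colour the vertices independently, giving $a$ the colour $c$ with probability $\tau_{z_a}f_c(\omega)$. The sum above is the expected number of monochromatic edges.
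\end{proof}

We remove the wild characters one coordinate plane at a time. Let $\ve_1,\dots,\ve_d$ be the standard basis, and let $\Sigma^*$ be the set of vectors in $\Sigma$ with no zero coordinate.

\begin{lemma}\label{lem:planes}
If $\chi(K^d,r)\le k$, then some $\mu\in\M$ is carried by tame characters and has $\widehat\mu=0$ on $\Sigma^*$. For $d=2$ it can be taken $T_K$-invariant.
\end{lemma}

\begin{proof}
Let $1\le j<d$. Suppose that $\mu\in\M$ has $\widehat\mu=0$ on $\Sigma^*$, and that $\mu$-almost every character is tame on each $K\ve_l$ with $l<j$. For $j=1$ we have already found such a measure. Let $T_K$ act on $V$ by rotating the plane $\Pi=K\ve_j+K\ve_{j+1}$.

Average $\mu$ along a F{\o}lner sequence of $T_K$, and let $\mu'\in\M$ be a limit point. It is $T_K$-invariant. For $u\in\Sigma^*$ at most four rotations move $u$ out of $\Sigma^*$, so $\widehat{\mu'}=0$ on $\Sigma^*$. For $l<j$ the rotations fix $K\ve_l$ pointwise, so $\mu$ and $\mu'$ have the same image in $\widehat{K\ve_l}$.

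Write $\mu'=\mu_t+\mu_w$ according as $x|_\Pi$ is tame or wild. Both parts are invariant, and $\mu_t\in\M$ by Lemma \ref{lem:restrict}. Let $u\in\Sigma^*$, and write $u=w+z$ with $0\ne w\in\Pi$ and $z$ orthogonal to $\Pi$. The positive measures
\[
\mu_w,\qquad(1+\cos2\pi x(z))\,\mu_w,\qquad(1+\sin2\pi x(z))\,\mu_w
\]
are invariant. By Theorem \ref{thm:rigid}, applied to their images in $\widehat\Pi$, their transforms vanish at $w$. A linear combination gives $\widehat{\mu_w}(u)=0$, and therefore $\widehat{\mu_t}(u)=0$.

So $\mu_t$ satisfies our hypotheses, and its characters are tame on $K\ve_l$ for all $l\le j+1$. After the step $j=d-1$ we have the required measure.
\end{proof}

A tame character of $V$ is a character of $V\otimes\Ad$, the restricted product of the spaces $K_v^d$ over $v\nmid5$. So it has local components $x_v$. Let $V_S$ be the restricted product over $v\in S$. The characters of $V_S$ are the tame characters with $x_v=0$ for all $v\notin S$.

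The spheres $\Sigma_v$, $v\in S$, are compact, and all but finitely many consist of integral vectors. Hence $\Sigma_S=\prod_{v\in S}\Sigma_v$ is a compact subset of $V_S$. By weak approximation $\Sigma$ is dense in it.

For $d\ge3$ we will use the \emph{strong approximation theorem} \cite[Theorem 7.12]{pr} in the following form: since $Q$ is isotropic at the places above $5$, the group $\Spin_Q(K)$ is dense in $\Spin_Q(K\otimes\Ad)$.

\begin{lemma}\label{lem:aniso}
If $\chi(K^d,r)\le k$, then some $\mu\in\M$ is carried by $\widehat{V_S}$ and has $\widehat\mu=0$ on $\Sigma_S$.
\end{lemma}

\begin{proof}
Take $\mu$ from Lemma \ref{lem:planes}. Its restriction to $\widehat{V_S}$ lies in $\M$ by Lemma \ref{lem:restrict}. It is enough to show that the transform of this restriction vanishes on $\Sigma$. Below, $v$ is a place outside $S$ which does not divide $5$.

\medskip

Let $d=2$. Then $\Sigma$ is one orbit of $T_K$ and $\Sigma^*\neq\emptyset$, so $\widehat\mu=0$ on $\Sigma$. As $-1$ is a square in $K_v$, there are coordinates on $K_v^2$ in which the rotations act as $\mathrm{diag}(t,t^{-1})$. By weak approximation some element of $T_K$ has $|t|_v\ne1$. A finite measure on $K_v$ which is invariant under multiplication by such a $t$ is carried by $0$. Hence $x_v=0$ almost everywhere, and $\mu$ is already carried by $\widehat{V_S}$.

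\medskip

Let $d\ge3$, and let $U$ be the set of points $gu$ with $g\in\Spin_Q(K\otimes\Ad)$ and $u\in\Sigma$. For a dense open set of $g$, the point $gu$ has no zero coordinate at a fixed real place. By strong approximation $U$ lies in the closure of $\Sigma^*$. Hence $\widehat\mu=0$ on $U$.

We claim that this property survives when $\mu$ is restricted to $\{x_v=0\}$. Write $x_v(z)=\psi(\langle\xi_v,z\rangle)$, where $\xi_v\in K_v^d$, $\psi$ is a fixed non-trivial character of $K_v$, and $\langle z,z\rangle=Q(z)$. Fix $u\in U$. There are uncountably many isotropic lines in $K_v^d$ which are not orthogonal to $u_v$. So we can choose $a$ with
\[
Q(a)=0,\qquad\langle a,u_v\rangle=1,\qquad\mu\{x:\xi_v\in K_v^*a\}=0 .
\]
For $y$ orthogonal to $a$ and $u_v$, consider the Eichler transformation
\[
z\mapsto z+\langle z,a\rangle y-\langle z,y\rangle a-\tfrac12Q(y)\langle z,a\rangle a .
\]
It is an isometry, and it is the square of the transformation belonging to $y/2$. So it comes from $\Spin_Q(K_v)$. Thus $u$ stays in $U$ when we add $y-\frac12Q(y)a$ to its component at $v$, and
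\[
\int e(x(u))\,e\Big(\psi\big(\langle\xi_v,y\rangle-\tfrac12Q(y)\langle\xi_v,a\rangle\big)\Big)\,d\mu(x)=0 .
\]
The polynomial in $y$ appearing here is constant only if $\xi_v\in K_va$. For a non-constant polynomial $P$ of degree at most two, the mean of $e(\psi(P(y)))$ over a ball tends to $0$ as the radius grows; this is clear in degree one and follows by Weyl differencing in degree two. Averaging over $y$ therefore gives $\int_{\{x_v=0\}}e(x(u))\,d\mu=0$, as claimed.

Apply the claim to the countably many places $v$ in turn and pass to the limit. As $\Sigma\subset U$, this completes the proof.
\end{proof}

The Hasse principle follows at once.

\begin{theorem}\label{thm:main}
Let $K$ be a real number field, let $d\ge2$, and let $r\ne0$ be a sum of $d$ squares in $K$. Then $\chi(K^d,r)=\chi(G_S)$, where $G_S$ is the graph of Definition \ref{def:local}.
\end{theorem}

\begin{proof}
One inequality comes from the diagonal embedding. For the other, let $\chi(K^d,r)\le k$, and let $H$ be a finite connected subgraph of $G_S$. Its edge vectors lie in $\Sigma_S$, so after a translation its vertices lie in $V_S$. By Lemmas \ref{lem:aniso} and \ref{lem:extract}, $H$ is $k$-colourable. The de Bruijn--Erd\H os theorem gives $\chi(G_S)\le k$.
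\end{proof}

\section{Quadratic fields, and distances in $\Q^3$}\label{sec:small}

We begin with Davies's conjecture, in a sharp form.

\begin{corollary}\label{cor:three}
Let $n>1$ be square-free and $K=\Q(\sqrt n)$. If $n\not\equiv1\pmod8$, then $\chi(K^3)=\chi(\R^3)$ and $\chi(K^4)=\chi(\R^4)$. If $n\equiv1\pmod8$, then $\chi(K^3)=2$ and $\chi(K^4)=4$.
\end{corollary}

\begin{proof}
In the first case the place above $2$ has degree two, so $S$ consists of the two real places. The graph $G_S$ projects onto $G(\R^d,1)$ and contains a diagonal copy of it. Thus $\chi(G_S)=\chi(\R^d)$.

In the second case $K$ embeds into $\Q_2$, and the classical colourings apply. Unit vectors of $\Q_2^3$ are integral with odd coordinate sum, which gives a two-colouring. Unit vectors of $\Q_2^4$ are units in the maximal order of the $2$-adic quaternions, whose residue field is $\FF_4$; this gives a four-colouring. The matching lower bounds already hold over $\Q$.
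\end{proof}

In the plane $S$ is always infinite. However, places with a large residue field have little influence. Let $\Oo_v$ be the ring of integers of $K_v$.

\begin{lemma}\label{lem:local}
Let $d=2$ and $r=1$. Let $v\in S$ be a finite place whose residue field has odd order $q$, and let $\sigma_v$ be the Haar probability measure of the group $\Sigma_v$. If a continuous character $x$ of $K_v^2$ is non-trivial on $\Oo_v^2$, then
\[
\Big|\int e(x(u))\,d\sigma_v(u)\Big|\le\Big(\frac3{q+1}\Big)^{1/4}.
\]
\end{lemma}

\begin{proof}
The extension $K_v(i)/K_v$ is unramified, and $\Sigma_v$ maps onto the circle $C\subset\FF_{q^2}$, which has $q+1$ points. Let $\varpi$ be a uniformizer, and let $l\ge1$ be minimal such that $x$ vanishes on $\varpi^l\Oo_v^2$.

If $l=1$, the integral is a mean over $C$. A non-zero element has at most two ordered representations as a sum of two points of $C$. So $u_1+u_2=u_3+u_4$ has at most $3(q+1)^2$ solutions in $C$. By Parseval's identity, the fourth powers of the absolute values of these means, over all characters of $\FF_{q^2}$, add up to at most $3$. The $q+1$ rotates of $x$ give the same mean, and the bound follows.

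If $l\ge2$, the elements of $\Sigma_v$ congruent to $1$ mod $\varpi^{l-1}$ reduce mod $\varpi^l$ onto the group $1+\varpi^{l-1}i\,\FF_q$. The mean of $e(x(\cdot))$ over the coset of $u$ is therefore zero, unless the non-trivial character $z\mapsto x(\varpi^{l-1}z)$ of $\FF_{q^2}$ vanishes on the line $iu\,\FF_q$. At most one line has this property, and it accounts for at most two points of $C$. This gives the smaller bound $2/(q+1)$.
\end{proof}

\begin{theorem}\label{thm:plane}
Let $H$ be a finite unit distance graph in $\R^2$ with $m\ge1$ edges. Let $N$ be $8$ times the product of the odd primes below $3m^4$. Then $\chi(\Q(\sqrt n)^2)\ge\chi(H)$ for every positive $n\equiv-1\pmod N$. In particular, for a suitable $N$ all these planes have chromatic number $\chi(\R^2)$.
\end{theorem}

\begin{proof}
Let $K=\Q(\sqrt n)$ and $k=\chi(K^2)$. For each prime $p\mid N$ the number $-n$ is a square in $\Q_p$, so $-1$ is a square in $K_v$ for $v\mid p$. Hence each finite place in $S$ has a residue field of odd order at least $3m^4$.

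Take $\mu$ from Lemma \ref{lem:aniso}. Let $R\subset V_S$ be the product of the groups $\Oo_v^2$ over the finite places in $S$, and let $\mu'$ be the restriction of $\mu$ to $R^\perp$. By Lemma \ref{lem:restrict}, with $A=V_S/R$, we have $\mu'\in\M$.

For $a\in\R^2$ let $h(a)\in V_S$ have component $a$ at both real places and $0$ elsewhere. Let $u\in\R^2$ be a unit vector. The function $\widehat\mu$ vanishes at every point with real components $u,u$ and finite components $u_v\in\Sigma_v$. Integrate over the $u_v$ with respect to $\prod\sigma_v$. The characters in $R^\perp$ contribute $\widehat{\mu'}(h(u))$, and Lemma \ref{lem:local} applies to each of the others at some place. We obtain
\[
\widehat{\mu'}(h(u))\le\Big(\frac3{3m^4+1}\Big)^{1/4}<\frac1m .
\]
By Lemma \ref{lem:extract}, $H$ is $k$-colourable. For the last assertion choose $H$ with $\chi(H)=\chi(\R^2)$.
\end{proof}

Finally we turn to the question of Benda and Perles. After scaling, we may assume that $r$ is a square-free positive integer. We use the theorem of El-Zahar and Sauer \cite{es}: if two finite graphs are not three-colourable, then neither is their product, with adjacency required in both coordinates.

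\begin{corollary}\label{cor:bp}
Let $r$ be a square-free positive integer which is a sum of three squares. Then $\chi(\Q^3,r)=2$ if $r$ is odd, and $\chi(\Q^3,r)=4$ if $r$ is even.
\end{corollary}

\begin{proof}
Every $u\in\Q_2^3$ with $Q(u)=r$ is integral. If $r$ is odd, the coordinate sum of $u$ is odd, so the graph is bipartite.

Let $r$ be even. Then $u$ has exactly two odd coordinates. Thus $u\in D\setminus2\ZZ_2^3$, where $D\subset\ZZ_2^3$ is the lattice of vectors with even coordinate sum. Since $D/2\ZZ_2^3$ has four elements, four colours suffice. These upper bounds are well known.

For the lower bound, note that $S=\{2,\infty\}$ and that $G(\R^3,r)$ contains a tetrahedron. By Theorem \ref{thm:main} and \cite{es}, it is enough to show that $G(\Q_2^3,r)$ has no proper three-colouring. Suppose that it has one.

By Hensel's lemma there are $a,b\in\ZZ_2$ with $a^2+ab+b^2=r/2$. Let $u,u',u''$ be the cyclic shifts of $(a,b,-a-b)$. Then $\{0,u,-u'\}$ and $\{0,u,-u''\}$ are triangles with a common edge, and $Q(u'-u'')=3r$. By Witt's theorem, any two points $z,z'$ with $Q(z-z')=3r$ are the tips of such a pair of triangles, so they have the same colour. The colouring is thus invariant under the group $\Lambda$ generated by the sphere $Q=3r$.

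The difference set of this sphere has an interior point, so $\Lambda$ is open, and hence is a $\ZZ_2$-module. It is invariant under permutations and sign changes of the coordinates, and it contains an integral vector with exactly two odd coordinates. Therefore it contains $2\ZZ_2^3$, and then $D$. In particular $u\in\Lambda$, so the adjacent points $0$ and $u$ have the same colour, a contradiction.
\end{proof}

Two limitations of these results should be pointed out.

\medskip

First, $\chi(G_S)$ is at most the minimum of the numbers $\chi(K_v^d,r)$ over $v\in S$, and we do not know whether equality always holds. For arbitrary graphs the corresponding statement is Hedetniemi's conjecture, which is false \cite{shitov}. For $d\ge3$ the set $S$ is finite, and \cite{es} shows at least that $G(K^d,r)$ is three-colourable only if one of the graphs $G(K_v^d,r)$ is.

\medskip

Second, the proofs exhibit no finite graphs. De Grey's graph gives an explicit modulus $N$ for which five colours are necessary in Theorem \ref{thm:plane}. The modulus needed to reach $\chi(\R^2)$ depends on the size of an extremal graph, for which we have no bound. The theorem moves the Hadwiger--Nelson problem into a four-dimensional rational vector space, one that contains no unit triangle since $\sqrt3\notin\Q(\sqrt n)$, but it does not decide between six and seven colours.

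\end{document}
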